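\documentclass[10pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\Ohat{\widehat{\mathcal{O}}}
\newcommand\KK{\mathbf{K}}
\newcommand\mH{{}^m\mathcal{H}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\IC{IC}
\DeclareMathOperator\codim{codim}
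\DeclareMathOperator\Supp{Supp}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\tr{tr}

\title{Decomposition and generic vanishing for cohomology jump loci in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lef\`evre showed that the cohomology jump ideals in a variety of representations are sub-mixed Hodge structures at the points underlying a variation of mixed Hodge structure. For a compact K\"ahler manifold and any reductive group, we describe globally the complex from which these ideals are extracted. Over the normalization of any component of the variety of irreducible representations, or of a jump locus, it is a direct sum of shifted coherent intersection complexes and satisfies relative hard Lefschetz. In rank one this comes from the decomposition theorem for the Albanese map; in higher rank no such map is available. For projective manifolds we bound the shifts, which gives codimension estimates for the jump loci. We also extend to stable bundles of any rank with vanishing Chern classes the generic vanishing theorems of Green-Lazarsfeld and Hacon, and the splitting theorems of Koll\'ar and Chen-Jiang in their Fourier-Mukai form.
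\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$, with K\"ahler form $\omega$. Let $G$ be a connected complex reductive group with a fixed linear representation. A homomorphism $\rho:\pi_1(X,x)\to G$ then defines a local system $V_\rho$, and we want to understand how its cohomology varies with $\rho$.

\subsection{Jump loci}
For a semisimple local system $W$, the \emph{cohomology jump loci} are the closed subsets
\begin{equation}
\Sigma^i_k(W):=\left\{\rho\in\Hom(\pi_1(X,x),G)\ \big|\ \dim H^i(X,V_\rho\otimes W)\geq k\right\}.
\end{equation}
In rank one their theory starts with Green-Lazarsfeld \cite{GL1,GL2} and Simpson \cite{Si2}. They are unions of translated sub-tori, and their codimension is bounded below in terms of the Albanese map \cite{GL1,Hac,PS}. These facts are now explained by a statement about the complex that computes all the cohomology groups at once. The decomposition theorem \cite{BBD} splits the direct image under the Albanese map into simple objects, and Schnell \cite{Sch} proved that the Fourier transform of each of them is a \emph{coherent intersection complex}. See \cite{PPS,BSS} for the K\"ahler case.

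In higher rank, the local structure at a semisimple point is described by Goldman-Millson \cite{GM}, Simpson \cite{Si1,Si3} and Budur-Wang \cite{BW}. Arapura \cite{Ara} showed that the loci are quaternionic, and Tran \cite{Tra} recently described their components in rank two. We know of no counterpart to the decomposition above.

\subsection{Hodge theory}
Lef\`evre \cite{Lef} proved that the ideals of the $\Sigma^i_k(W)$ in the completed local ring $\Ohat_\rho$ are sub-mixed Hodge structures when $V_\rho$ and $W$ underlie admissible variations of mixed Hodge structure, and drew global consequences in rank one. We obtain global consequences in every rank by using one more piece of Hodge theory, the \emph{polarization}.

Let $R\subset\Hom(\pi_1(X,x),G)$ be the open subscheme of \emph{irreducible} representations, those whose image lies in no proper parabolic subgroup. A \emph{jump component} is a reduced irreducible component of $R$, or of a finite intersection of jump loci in $R$; the linear representation of $G$ and the system $W$ may vary from one locus to another. Let $Z$ be the normalization of a jump component. Fix $W$ and let $\cV$ be the family of local systems $V_z:=V_{\rho(z)}\otimes W$, for $z\in Z$. The \emph{universal complex}
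\begin{equation}
K:=R\Gamma(X,\cV)[n]
\end{equation}
is a perfect complex on $Z$, with $H^i(K_z)=H^{n+i}(X,V_z)$. Its minors generate the jump ideals. The class of $\omega$ gives a morphism $L:K\to K[2]$. We call \emph{strata} the connected components of the level sets of $z\mapsto\sum_i\dim H^i(K_z)$.

\begin{theorem}[{\S~\ref{section:proof-main}}]\label{theorem:A}
The variety $Z$ is smooth, and each stratum $S$ is smooth of even codimension $2c_S$. There are algebraic vector bundles $B_{S,k}$ on $S$, zero unless $|k|+c_S\leq n$, and an isomorphism in $D^b_{\mathrm{coh}}(Z)$
\begin{equation}
K\simeq\bigoplus_{k\in\ZZ}\bigoplus_S\IC(B_{S,k})[-k].
\end{equation}
For $k\geq0$, the morphism $L^k$ induces isomorphisms $B_{S,-k}\simeq B_{S,k}$.
\end{theorem}

The coherent intersection complex $\IC(B)$ is supported on $\overline S$ and is uniquely determined by $B$ (Definition~\ref{definition:IC}). Thus finitely many vector bundles determine all the jump ideals on $Z$. The smoothness of $Z$ is in substance Verbitsky's desingularization theorem \cite{Ver}; the new assertions are the decomposition and the Lefschetz isomorphisms.

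\subsection{Generic vanishing}
Assume now that $X$ is projective and $\omega$ is an ample class. One can replace $R$ by the corresponding space of framed stable $G$-Higgs bundles, and $K$ by the direct image of the Dolbeault complex of the Higgs bundles $(V_z,\theta_z)$. We prove Theorem~\ref{theorem:A} in this setting too. For the next two theorems we take $Z$ of this kind, and \emph{stable under scaling of the Higgs field}. The last condition is automatic for the components of the moduli space, and for those of the jump loci with unitary $W$. Put
\begin{equation}
I:=\left\{(y,z)\in X\times Z\ \big|\ \theta_z(y):V_{z,y}\to V_{z,y}\otimes T_y^*X\ \text{is not injective}\right\},\qquad \delta:=\dim I-\dim Z.
\end{equation}
The set $I$ is the image of the zero locus of the tautological one-form on the universal spectral cover, so $\delta$ is an excess dimension. In rank one with trivial $W$, it is zero when the Albanese map is finite.

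\begin{theorem}[{\S~\ref{section:GV}}]\label{theorem:B}
One has $B_{S,k}=0$ for $|k|>\delta$. For every $i\geq0$,
\begin{equation}
\codim_Z\left\{z\ \big|\ H^{n\pm i}_{\mathrm{Dol}}(X,V_z)\neq0\right\}\geq2(i-\delta).
\end{equation}
Along a component where equality holds, $\dim H^{n+i-l}_{\mathrm{Dol}}(X,V_z)\geq\binom{2(i-\delta)}{l}$ for all $l\geq 0$.
\end{theorem}

Through Simpson's homeomorphism of moduli spaces \cite{Si3}, the same estimates hold in the corresponding component of representations.

Next let $W$ be unitary, and let $N$ be a connected component of the locus in $Z$ where the Higgs field of the principal bundle vanishes. The normalization of any component of the space of framed stable bundles with vanishing Chern classes is such an $N$. Let $\pi:X\times N\to N$ be the projection, and let $\kappa$ be the codimension in $Z$ of $\{z\mid(y,z)\in I\}$ for general $y\in X$. In rank one, $\kappa$ is the dimension of the Albanese image.

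\begin{theorem}[{\S~\ref{section:unitary}}]\label{theorem:C}
The variety $N$ is smooth, and the universal vector bundle $\cV$ on $X\times N$ has the following properties.
\begin{enumerate}
\item $R\pi_*\cV\simeq\bigoplus_i(R^i\pi_*\cV)[-i]$, and each $R^i\pi_*\cV$ is a direct sum of torsion-free sheaves on the reduced subvarieties $\overline{S\cap N}$.
\item $\codim_N\{z\mid H^i(X,V_z)\neq0\}\geq\kappa-i$ for all $i$, and $R^i\pi_*\cV=0$ for $i<\kappa$.
\end{enumerate}
\end{theorem}

For the Poincar\'e line bundle, (2) is due to Green-Lazarsfeld \cite{GL1} and Hacon \cite{Hac}, while (1) is the Fourier-Mukai form of the splitting of Koll\'ar \cite{Kol} and of the Chen-Jiang decomposition \cite{CJ,PPS}.

\subsection{Method and scope}
By Goldman-Millson theory, $K$ is described near a point $z$ by the action on $H^\bullet(X,V_z)$ of an exterior algebra $\bigwedge T$, where $T\subset H^1(X,\ad_\rho)$ is stable under an antilinear operator $j$ with $j^2=-1$. In rank one such modules are studied in \cite{LPS}. The proof then has three steps.
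\begin{enumerate}
\item The pull-back of an ample class from the Albanese variety is replaced by an element $\sigma=\sum a_l\wedge ja_l$ of $\bigwedge^2T$. It acts through a class with matrix coefficients, so the usual notion of nefness does not apply. The key Lemma~\ref{lemma:key} shows, from the Hodge-Riemann relations alone, that it behaves like a nef class.
\item The filtration defined by $\sigma$ is identified with the perverse coherent filtration of $K$. The use of hard Lefschetz to bound codimensions is taken from \cite{BSS}.
\item The supports are split off one stratum at a time, on the model of de Cataldo-Migliorini \cite{dCM}.
\end{enumerate}
For the estimates we combine this with the Hitchin map. The idea of using its integrability, and the zeros of the Higgs field, to study higher rank jump loci is due to Arapura \cite{Ara}.

Unlike \cite{Lef}, we do not treat open varieties. A reducible semisimple representation is irreducible in a Levi subgroup, to which our results apply, but we claim no decomposition across the reducible locus. We also say nothing about points of geometric origin.

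\section{Formulas}
We collect here the homological and linear algebra that will be used.

\subsection{Perfect complexes}
Let $P$ be a perfect complex on a smooth variety $Z$. We write $P_z$ for its derived fiber and $\Sigma^i(P):=\{z\mid H^i(P_z)\neq0\}$. Near $z$, it is represented by a minimal complex with terms $H^i(P_z)\otimes\cO$. The linear part of the differential gives an action of $T_zZ$ on $H^\bullet(P_z)$ by operators of degree one, functorial in $P$. This is the derivative complex of \cite{GL1}.

\begin{lemma}\label{lemma:depth}
Let $Y\subset Z$ be closed and $s\in\ZZ$. If $\codim_Z(Y\cap\Sigma^i(P))\geq s-i$ for all $i$, then the local cohomology sheaves $\cH^i_Y(P)$ vanish for $i<s$. For $Y=Z$, this says that $\cH^i(P)=0$ for $i<s$.
\end{lemma}

\begin{proof}
The Cousin resolution of $\cO_Z$ gives a finite filtration of the complex computing $\cH^\bullet_Y(P)$. Its graded pieces are sums, over the scheme points $\xi\in Y$, of the complexes $P\otimes E(\xi)[-\codim\xi]$, where $E(\xi)$ is the injective hull of the residue field. By hypothesis the minimal model of $P$ at $\xi$ lies in degrees $\geq s-\codim\xi$.
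\end{proof}

\subsection{Perverse coherent sheaves}\label{section:perverse}
See \cite{Kas,AB,Sch}. There is a bounded t-structure on $D^b_{\mathrm{coh}}(Z)$ with
\begin{align*}
{}^mD^{\leq0}&=\{P\mid\codim\Supp\cH^i(P)\geq2i\ \text{for all}\ i\},\\
{}^mD^{\geq0}&=\{P\mid\codim\Supp\cH^i(P^\vee)\geq2i-1\ \text{for all}\ i\}.
\end{align*}
We denote its cohomology functors by $\mH^k$. The same formulas define a t-structure over the completed local rings, and completion is t-exact. A complex with $\codim\Sigma^i(P)\geq2|i|$ for all $i$ lies in the heart.

\begin{definition}\label{definition:IC}
Let $\iota:S\hookrightarrow Z$ be smooth, irreducible and locally closed of codimension $2c$, with boundary $\partial S=\overline S\setminus S$. Let $B$ be a vector bundle on $S$. A perfect complex $P$ is an \emph{intersection complex} of $B$ if it is identified with $\iota_*B[-c]$ on $Z\setminus\partial S$, and
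\begin{equation}
\codim_Z(\partial S\cap\Sigma^i(P))\geq2|i|+2\quad\text{for all}\ i.
\end{equation}
\end{definition}

If $P,P'$ are two of these, Lemma~\ref{lemma:depth} applies to $P^\vee\otimes P'$ with $Y=\partial S$ and $s=2$. So morphisms extend uniquely from $Z\setminus\partial S$. The intersection complex, when it exists, is therefore unique up to unique isomorphism, and we denote it by $\IC(B)$.

We use Deligne's criterion in the form of \cite[\S~2]{Del}. If $L:K\to K[2]$ induces isomorphisms $L^k:\mH^{-k}K\to\mH^kK$ for all $k\geq0$, then $K\simeq\bigoplus(\mH^kK)[-k]$. There is a distinguished such decomposition. It is generated under $L$ by the unique lifts to $K$ of the primitive parts of the $(\mH^{-k}K)[k]$ that are killed by $L^s:K\to({}^m\tau_{\geq s}K)[2s]$ for all $s>k$. In particular its projectors are functorial for isomorphisms of $(K,L)$, and do not change when $L$ is multiplied by a non-zero scalar.

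\subsection{Lefschetz operators}\label{section:lefschetz}
Let $H$ be a finite-dimensional graded complex vector space. Let $Q$ be a non-degenerate sesquilinear form that pairs $H^{-k}$ with $H^k$ and is $(-1)^k$-Hermitian there. An operator $L$ of degree $2$ with $Q(L\alpha,\beta)=-Q(\alpha,L\beta)$ \emph{polarizes} $(H,Q)$ if, for all $k\geq0$:
\begin{itemize}
\item $L^k:H^{-k}\to H^k$ is bijective,
\item $Q(\alpha,L^k\alpha)>0$ for every non-zero $\alpha\in H^{-k}$ that is \emph{primitive}, meaning $L^{k+1}\alpha=0$.
\end{itemize}
Then $L$ is part of an $\mathfrak{sl}_2$-triple $(L,\Lambda,\deg)$. The Weil element $w=e^Le^{-\Lambda}e^L$ sends $L^s\alpha/s!$ to $(-1)^sL^{k-s}\alpha/(k-s)!$ for primitive $\alpha\in H^{-k}$. Hence
\begin{equation}\label{equation:Q}
Q(\alpha,\beta)=\langle w\alpha,\beta\rangle
\end{equation}
defines a graded inner product, for which $\Lambda=L^*$. Conversely, a graded inner product with $[L,L^*]=\deg$ defines by \eqref{equation:Q} a form polarized by $L$.

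An operator $a$ of degree one commuting with $L$ is a highest weight vector of weight one in $\End(H)$, so $waw^{-1}=-[L^*,a]$. Therefore, for any operator $b$,
\begin{equation}\label{equation:dictionary}
[L^*,a]=b^*\quad\Longleftrightarrow\quad Q(a\alpha,\beta)=-Q(\alpha,b\beta)\ \text{for all}\ \alpha,\beta.
\end{equation}

Let $\sigma$ be a second $Q$-skew operator of degree $2$, commuting with $L$. Let $P_k\subset H$ be the $\CC[\sigma]$-submodule generated by the spaces $H^{k-l}\cap\Ker(\sigma^{l+1})$, $l\geq0$. It is the sum of the Jordan strings of $\sigma$ centered in degree $\leq k$. An operator of degree $r$ commuting with $\sigma$ sends $P_k$ to $P_{k+r}$. The form $Q$ induces a pairing between $\Gr_k:=P_k/P_{k-1}$ and $\Gr_{-k}$.

\begin{theorem}[{\cite{CKS}; see \cite[Theorems 1.7 and 1.9]{AHL}}]\label{theorem:CKS}
Assume that $L+t\sigma$ polarizes $(H,Q)$ for all $t>0$. Then $L^k:\Gr_{-k}\to\Gr_k$ is bijective for $k\geq0$. Moreover $Q(\alpha,L^k\sigma^l\alpha)>0$ for every non-zero $\alpha\in\Gr_{-k}$ of degree $-k-l$ killed by $L^{k+1}$ and $\sigma^{l+1}$.
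\end{theorem}

To match the conventions of \cite{AHL}, treat the even and odd parts separately as real vector spaces $M^i=H^{2i-d}$, with the form $(-1)^i\operatorname{Re}Q$.

Give bidegree $(k,i-k)$ to the part of degree $i$ of $\Gr_k$. By the theorem, $L$ and $\sigma$ generate commuting actions of $\mathfrak{sl}_2$ on $\Gr=\bigoplus\Gr_k$, and \eqref{equation:Q} with $w=w_Lw_\sigma$ defines an inner product for which $L^*,\sigma^*$ are the lowering operators. Let $a$ commute with $L$ and $\sigma$ on $\Gr$. If $a$ has bidegree $(1,0)$, it commutes with $w_\sigma$ and \eqref{equation:dictionary} remains valid. If it has bidegree $(0,1)$, then \eqref{equation:dictionary} is valid with $\sigma$ in place of $L$.

\section{Polarized modules}
A \emph{quaternionic space} is a finite-dimensional complex vector space $T$ with an antilinear map $j$ such that $j^2=-1$. A \emph{$T$-module} is a finite-dimensional graded module over $\bigwedge T$, with $T$ in degree one. For a $T$-module $H$, we denote by $\KK(H)$ the complex of trivial vector bundles on the affine space $T$ whose fiber at $a$ is $(H,a)$.

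\begin{definition}
A $T$-module $H$ is \emph{polarized} by an operator $L$ of degree $2$ commuting with $T$ if it has a graded inner product such that
\begin{equation}\label{equation:kahler}
[L,L^*]=\deg,\qquad[L^*,a]=(ja)^*\quad\text{for all}\ a\in T.
\end{equation}
\end{definition}

\subsection{Linearity}
Let $H$ be polarized by $L$. Let $a\in T$, $b=ja$ and $\Delta_a=aa^*+a^*a$, so that the cohomology of $(H,a)$ is $\Ker\Delta_a$. Taking adjoints in \eqref{equation:kahler} gives $b=[a^*,L]$, whence $[\Delta_a,L]=ab+ba=0$. Thus $\Ker\Delta_a$ is stable under $L$ and $L^*$, and
\begin{equation}\label{equation:HL-a}
L\ \text{satisfies hard Lefschetz on the cohomology of}\ (H,a).
\end{equation}
Applying $[L^*,-]$ to the relations $a^2=0$ and $ab+ba=0$ gives $ab^*+b^*a=0$ and $\Delta_b=\Delta_a$. Hence
\begin{equation}\label{equation:laplace}
\Delta_{a+ja}=2\Delta_a.
\end{equation}
The following lemma therefore applies to the jump loci of $\KK(H)$. It is the linear case of \cite{Ver}.

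\begin{lemma}\label{lemma:linear}
Let $C$ be a closed algebraic cone in a quaternionic space, such that $a+ja\in C$ for all $a\in C$. Then the irreducible components of $C$ are $j$-stable linear subspaces.
\end{lemma}

\begin{proof}
Let $C'$ be a component and $f$ a polynomial vanishing on $C$. On $C'_{\mathrm{reg}}\times C'_{\mathrm{reg}}$, the function $f(a+ja')$ is holomorphic in $a$, antiholomorphic in $a'$, and zero on the diagonal. So it is zero, and $C'+jC'\subset C$. This sum is irreducible and contains $C'$, so it equals $C'$. It also contains $jC'$. Thus $jC'=C'$ and $C'+C'=C'$.
\end{proof}

\subsection{Positivity}
Let $H$ be polarized by $L$ and define $Q$ by \eqref{equation:Q}. By \eqref{equation:dictionary},
\begin{equation}\label{equation:adjoint}
Q(a\alpha,\beta)=-Q(\alpha,(ja)\beta).
\end{equation}
It follows that the operators $a\,(ja)$ are $Q$-skew. They commute with $T$.

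\begin{lemma}\label{lemma:key}
Let $L'$ be an operator that commutes with $T$ and polarizes $(H,Q)$. Then $L'+a\,(ja)$ polarizes $(H,Q)$ for every $a\in T$.
\end{lemma}

\begin{proof}
Write $b=ja$, and let $\alpha\in H^{-k}$, $k\geq1$, be killed by $(L'+ab)^k$. Since $(ab)^2=0$,
\begin{equation}\label{equation:key}
L'^k\alpha+kL'^{k-1}ab\,\alpha=0.
\end{equation}
Multiplying by $a$ gives $L'^ka\alpha=0$, so $a\alpha\in H^{-(k-1)}$ is primitive for $L'$. Multiplying by $L'$ gives $L'^{k+1}\alpha=kbL'^ka\alpha=0$, so $\alpha$ is primitive too. Now pair \eqref{equation:key} with $\alpha$. By \eqref{equation:adjoint} and $ab=-ba$, we get
\[
Q(\alpha,L'^k\alpha)+k\,Q(a\alpha,L'^{k-1}a\alpha)=0.
\]
Both terms are non-negative, so $\alpha=0$.

Replacing $a$ by $\sqrt t\,a$, we see that $L'+tab$ satisfies hard Lefschetz for all $t\geq0$. Its primitive spaces then vary continuously, and the Hermitian forms on them are never degenerate. They are positive for $t=0$, hence for $t=1$.
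\end{proof}

Choose a basis of $T$ of the form $a_1,ja_1,\dots,a_d,ja_d$, and put
\begin{equation}\label{equation:sigma}
\sigma:=\sum_{l=1}^da_l\wedge ja_l.
\end{equation}
By repeated use of the lemma, $L+t\sigma$ polarizes $(H,Q)$ for all $t\geq0$. So Theorem~\ref{theorem:CKS} applies.

\begin{lemma}\label{lemma:graded}
The $P_k$ are sub-$T$-modules of $H$. The $T$-module $M_k$, obtained from $\Gr_k$ by subtracting $k$ from the degrees, is polarized by $\sigma$. The map $L^k:M_{-k}\to M_k$ is an isomorphism of $T$-modules.
\end{lemma}

\begin{proof}
Each $a\in T$ sends $P_k$ to $P_{k+1}$, and so induces an operator $\bar a$ of bidegree $(1,0)$ on $\Gr$. These operators anticommute, commute with $L$ and $\sigma$, and satisfy \eqref{equation:adjoint}. With $b=ja$, the end of \S~\ref{section:lefschetz} gives $[L^*,\bar a]=\bar b^*$. Hence
\[
\tr(\bar b^*\bar b)=\tr(L^*\bar a\bar b)-\tr(L^*\bar b\bar a)=2\tr(L^*\bar a\bar b).
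\]
Now $\sum_l\bar a_l\bar b_l$ is the map $\Gr_k\to\Gr_{k+2}$ induced by $\sigma$, which is zero because $\sigma$ preserves $P_k$. So all the $\bar b_l$ vanish, and so do the $\bar a_l=-[\bar b_l^*,L]$. This proves that $T$ preserves $P_k$.

Each $a\in T$ now induces on $\Gr$ an operator of bidegree $(0,1)$, which commutes with $L$ and $\sigma$ and satisfies \eqref{equation:adjoint}. By \S~\ref{section:lefschetz} again, $[\sigma^*,a]=(ja)^*$. The last assertion is Theorem~\ref{theorem:CKS}.
\end{proof}

\subsection{Modules polarized by \texorpdfstring{$\sigma$}{sigma}}

\begin{lemma}\label{lemma:perverse}
If the $T$-module $M$ is polarized by $\sigma$, then $\codim_T\Sigma^i(\KK(M))\geq2|i|$ for all $i$.
\end{lemma}

\begin{proof}
A component $T_0$ of $\Sigma^i(\KK(M))$ is a $j$-stable subspace, of codimension $2c$ say. Let $a\in T_0$ be general and $v\in T_0$. The rank of $a+tv$ on $M$ is constant for small $t$, so every cocycle $\alpha$ of $(M,a)$ extends to a holomorphic family $\alpha_t$ with $(a+tv)\alpha_t=0$. Differentiating shows that $v\alpha$ is a coboundary.

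Hence the cohomology of $(M,a)$ is a module over $\bigwedge(T/T_0)$, and is killed by $\sigma^{c+1}$. By \eqref{equation:HL-a} it lies in degrees $[-c,c]$. So $|i|\leq c$.
\end{proof}

\begin{lemma}\label{lemma:free}
Let $M$ be polarized by $\sigma$, and let $T_0\subset T$ be a subspace of codimension $2c$ acting by zero. Then
\[
\KK(M)\simeq\cO_{T_0}^{\oplus r}[-c]\oplus\KK(M'),\qquad r=\dim M^{-c},
\]
where $M'$ lies in degrees $|i|<c$.
\end{lemma}

\begin{proof}
As $\sigma^{c+1}$ acts by zero, $M$ lies in degrees $[-c,c]$. The map $\bigwedge(T/T_0)\otimes M^{-c}\to M$ is bijective in degree $c$, because $\sigma^c:M^{-c}\to M^c$ is. So it is injective on the socle, hence injective. Free modules over an exterior algebra are injective, so it has a graded complement $M'$, which is zero in degrees $\pm c$. The complex attached to the free summand is a sum of Koszul resolutions of $\cO_{T_0}[-c]$.
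\end{proof}

\section{Geometry}\label{section:geometry}

\subsection{Representations and Higgs bundles}
We treat two cases together. In the \emph{Betti case}, $R$ is the scheme of irreducible representations. In the \emph{Dolbeault case}, $X$ is projective and $R$ is the corresponding open subscheme of stable points in the moduli scheme of framed $G$-Higgs bundles \cite[\S~9]{Si3}. Jump loci are then defined with Dolbeault cohomology.

In both cases a point $\rho\in R$ has a harmonic reduction to a maximal compact subgroup. It makes $\ad_\rho$ and $V=V_\rho\otimes W$ into harmonic bundles \cite{Si1}. The flat connection is $D=D'+D''$, with $D''=\bar\partial+\theta$ and $D'=\partial+\theta^\dagger$. Here $u\mapsto u^\dagger$ is the antilinear involution of $\ad_\rho$ which acts as the adjoint in every associated bundle. The Laplacians of $D$, $D'$, $D''$ are proportional and commute with $L$ and $L^*$. We identify both kinds of cohomology with the harmonic forms; cup product is then the harmonic projection of the wedge product.

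Since $\rho$ is irreducible, $H^0(X,\ad_\rho)$ is the center $\mathfrak z$ of the Lie algebra $\mathfrak g$ of $G$.

\subsection{The K\"ahler identity}
On forms with values in $\ad_\rho$, define
\begin{equation}
j(\xi\otimes u):=(\sqrt{-1})^{p-q}\,\bar\xi\otimes u^\dagger\qquad\text{for}\ \xi\ \text{of type}\ (p,q).
\end{equation}
This operator is antiunitary, changes the sign of the bracket, and satisfies $jD''=-\sqrt{-1}\,D'j$. So it commutes with the harmonic projection, and makes $H^1(X,\ad_\rho)$ a quaternionic space.

For a one-form $a$ with values in $\ad_\rho$, the identity $[L^*,a\wedge]=(ja\wedge)^*$ holds pointwise on forms with values in $V$. Indeed, by linearity one may take $a=e_1\otimes u$, where $\omega=e_1\wedge e_2+\cdots$ in an orthonormal real coframe. Then $ja=e_2\otimes u^\dagger$, and $[L^*,e_1\wedge]=(e_2\wedge)^*$. Projecting to harmonic forms, we conclude that \eqref{equation:kahler} holds on
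\[
H:=H^\bullet(X,V)[n]
\]
for all $a\in H^1(X,\ad_\rho)$. The same applies to $H^\bullet(X,\ad_\rho)[n]$.

Let $C\subset H^1(X,\ad_\rho)$ be the cone with equations $[a,a]=0$. For every $j$-stable linear subspace $T\subset C$, the space $H$ is thus a $T$-module polarized by $L$.

\begin{lemma}\label{lemma:cone}
If $a\in C$, then $\CC a+\CC\,ja\subset C$.
\end{lemma}

\begin{proof}
Put $b=ja$. Then $[b,b]=-j[a,a]=0$. Let $d_a,d_b$ be the brackets with $a,b$ on $H^\bullet(X,\ad_\rho)$. As $d_a^2=0$, the operator $d_b^*=[L^*,d_a]$ anticommutes with $d_a$. Since $[a,b]=d_ab=d_ba$,
\[
\|[a,b]\|^2=\langle d_b^*d_ab,a\rangle=-\langle d_ad_b^*b,a\rangle.
\]
This vanishes, because $d_b^*b$ lies in $H^0(X,\ad_\rho)=\mathfrak z$, which is killed by $d_a$.
\end{proof}

\subsection{Goldman-Millson theory}

\begin{theorem}[{\cite{GM}, \cite[\S~10]{Si3}, \cite{BW}}]\label{theorem:GM}
The completion of $R$ at $\rho$ is isomorphic to the completion of $C\times\mathfrak g/\mathfrak z$ at the origin. For every linear representation of $G$ and every $W$, this isomorphism identifies the universal complex, compatibly with $L$, with $H\otimes\Ohat_\rho$ equipped with multiplication by the tautological element of $H^1(X,\ad_\rho)\otimes\Ohat_\rho$.
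\end{theorem}

The second assertion is usually stated for the jump ideals only, so we recall why it holds for the complex. For $\mathsf d=D$ or $D''$, there are quasi-isomorphisms \cite[Lemma~2.2]{Si1}
\[
(A^\bullet,\mathsf d)\longleftarrow(\Ker D',D'')\longrightarrow(H^\bullet,0),
\]
where $A^\bullet$ denotes smooth forms with values in $\ad_\rho$ or in $V$. They respect the bracket, the action and $L$. The second one is surjective, so the tautological Maurer-Cartan element lifts to a formal Maurer-Cartan element $u$ of $\Ker D'$. The isomorphism of the theorem is given by the family $\mathsf d+u$ together with changes of framing. Twisting the diagram for $V$ by $u$ gives compatible quasi-isomorphisms modulo every power of the maximal ideal, as required.

\begin{definition}
A perfect complex $K$ on a smooth irreducible variety $Z$, with a morphism $L:K\to K[2]$, is \emph{polarizable} if the following holds at every closed point $z$. There are a quaternionic space $T$, a polarized $T$-module $(H,L)$, and an isomorphism between the completions of $(Z,z)$ and of $(T\times\mathbb A^e,0)$ for some $e$, under which $(K,L)$ becomes the pull-back of $(\KK(H),L)$.
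\end{definition}

\begin{corollary}\label{corollary:polarizable}
The normalization $Z$ of a jump component is smooth, and its universal complex is polarizable.
\end{corollary}

\begin{proof}
By Theorem~\ref{theorem:GM}, a finite intersection of jump loci corresponds at $\rho$ to $C_1\times\mathfrak g/\mathfrak z$, where $C_1\subset C$ is cut out by conditions of the form $\dim H^i(H,a)\geq k$. By Lemma~\ref{lemma:cone} and \eqref{equation:laplace}, the cone $C_1$ is stable under $a\mapsto a+ja$. By Lemma~\ref{lemma:linear}, its components are $j$-stable subspaces $T$.

The formal branches of a jump component at $\rho$ are therefore among the completions of the $T\times\mathfrak g/\mathfrak z$. They are smooth, and normalization commutes with completion, so they are the completions of $Z$ at the points above $\rho$. We have seen that $H$ is a polarized $T$-module.
\end{proof}

\section{Proof of the main theorem}\label{section:proof-main}
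By Corollary~\ref{corollary:polarizable}, Theorem~\ref{theorem:A} follows from the next statement, in which $X$ no longer appears. The bound $|k|+c_S\leq n$ holds because the fibers of $\IC(B_{S,k})[-k]$ along $S$ occupy the degrees $[k-c_S,k+c_S]$.

\begin{theorem}\label{theorem:abstract}
Let $(K,L)$ be polarizable. Then its strata $S$ are smooth of even codimension $2c_S$, and
\[
K\simeq\bigoplus_k(\mH^kK)[-k],\qquad\mH^kK=\bigoplus_S\IC(B_{S,k}),\qquad L^k:B_{S,-k}\xrightarrow{\ \sim\ }B_{S,k}.
\]
The second decomposition is unique. Moreover each $P=\IC(B_{S,k})$ has the following properties.
\begin{enumerate}
\item Its fibers along a stratum $S'$ lie in degrees $|i|\leq c_{S'}$, with strict inequality if $S'\neq S$.
\item At every closed point $z$, any element $\sigma$ as in \eqref{equation:sigma} satisfies hard Lefschetz on $H^\bullet(P_z)$.
\end{enumerate}
\end{theorem}

We divide the proof into three lemmas.

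\begin{lemma}\label{lemma:strata}
In the local model at $z$, the stratum through $z$ is $T_0\times\mathbb A^e$, where $T_0$ is the $j$-stable subspace of elements of $T$ acting by zero on $H$. In particular the strata are smooth of even codimension. Every component of $\Sigma^i(K)$ is the closure of a stratum.
\end{lemma}

\begin{proof}
Near $z$, the stratum is cut out by the entries of the differential of a minimal complex. In the local model these are the linear forms defining $T_0$. This subspace is $j$-stable because $ja=[a^*,L]$ on $H$. Each $\dim H^i(K_z)$ is upper semicontinuous and their sum is constant on a stratum, so each is constant there. Thus $\Sigma^i(K)$ is a finite union of strata.
\end{proof}

\begin{lemma}\label{lemma:RHL}
The completion of $\mH^kK$ at $z$ is the pull-back of $\KK(M_k)$. The morphisms $L^k:\mH^{-k}K\to\mH^kK$ are isomorphisms, and $K\simeq\bigoplus(\mH^kK)[-k]$.
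\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:graded}, the $\KK(P_k)$ form a filtration of $\KK(H)$ by subcomplexes, with graded pieces $\KK(M_k)[-k]$. By Lemma~\ref{lemma:perverse}, each $\KK(M_k)$ lies in the heart, and so does its flat pull-back to the completion. So this filtration is the one by perverse truncations. The map induced by $L^k$ comes from the isomorphism $M_{-k}\to M_k$. Since completion is t-exact, $L^k:\mH^{-k}K\to\mH^kK$ is an isomorphism after completion at every closed point, hence an isomorphism. We conclude by Deligne's criterion.
\end{proof}

\begin{lemma}
Each $\mH^kK$ is a direct sum of intersection complexes $\IC(B_{S,k})$ satisfying property \textup{(1)}.
\end{lemma}

\begin{proof}
Order the strata $S_1,S_2,\dots$ by increasing total Betti number. Then $U_m=S_1\cup\dots\cup S_m$ is open, and $S_m$ is closed in it. We construct the decomposition on $U_m$ by induction, starting from $U_0=\emptyset$. Write $\iota:S_m\hookrightarrow U_m$, $c=c_{S_m}$ and $P=\mH^kK|_{U_m}$.

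By Lemmas~\ref{lemma:free}, \ref{lemma:strata} and~\ref{lemma:RHL}, the completion of $P$ at a point of $S_m$ has the form
\begin{equation}\label{equation:local-splitting}
\iota_*\cO^{\oplus r}[-c]\oplus\KK(M'),\qquad M'\ \text{in degrees}\ |i|<c.
\end{equation}
So the derived restriction $\iota^*P$ lies in degrees $[-c,c]$. The complex $\iota^!P$, which is $\iota^*P[-2c]$ twisted by a line bundle, lies in degrees $\geq c$. Put $A=\cH^c(\iota^!P)$ and $B=\cH^c(\iota^*P)$. Adjunction and truncation give morphisms
\[
\iota_*A[-c]\longrightarrow P\longrightarrow\iota_*B[-c].
\]
Their formation commutes with completion and with direct sums. For the first summand of \eqref{equation:local-splitting} both are isomorphisms, and for the second one $A=B=0$. So $B$ is locally free and the composition is an isomorphism. Therefore
\[
P=\iota_*B[-c]\oplus P'
\]
on all of $U_m$, where the fibers of $P'$ along $S_m$ lie in degrees $|i|<c$.

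The fibers of $P'^\vee\otimes P'$ along $S_m$ lie in degrees $\geq2-2c$. By Lemma~\ref{lemma:depth} with $s=2$, restriction $\End(P')\to\End(P'|_{U_{m-1}})$ is bijective, and the same holds over every open subset of $U_m$. The projectors given by induction on $P'|_{U_{m-1}}=P|_{U_{m-1}}$ thus extend to orthogonal projectors of $P'$, with sum the identity. Projectors split in $D^b_{\mathrm{coh}}$, so $P'=\bigoplus_{l<m}P'_l$.

Outside $\overline{S_l}$, the identity of $P'_l$ is zero away from $S_m$, hence zero. So $P'_l$ is supported on $\overline{S_l}$. It satisfies (1) along $S_m$ because $P'$ does. Finally (1) implies the inequalities of Definition~\ref{definition:IC}, since $\partial S_l\cap\Sigma^i(P'_l)$ is contained in the strata $S'$ with $c_{S'}\geq|i|+1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theorem:abstract}]
Let $P,P'$ be two of the intersection complexes, attached to different strata. By (1), the fibers of $P^\vee\otimes P'$ along any stratum $S$ lie in degrees $\geq1-2c_S$. Lemma~\ref{lemma:depth} with $Y=Z$ and $s=1$ gives $\Hom(P,P')=0$. This proves uniqueness, and shows that $L^k$ respects the summands.

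For (2), the action of $T$ on fibers is functorial. So $H^\bullet(P_z)$ is a direct summand of the $T$-module $M_k$, on which $\sigma$ satisfies hard Lefschetz. Lemma~\ref{lemma:RHL} holds for every choice of basis in \eqref{equation:sigma}, so this applies to every $\sigma$.
\end{proof}

\section{Application to the global structure}

\subsection{Cohomology sheaves}
The sheaves $\cH^i(K)$ are the higher rank analogues of the cohomological Alexander modules.

\begin{corollary}
In the situation of Theorem~\ref{theorem:A}, each $\cH^i(K)$ is the direct sum of a reflexive sheaf and a torsion sheaf.
\end{corollary}

\begin{proof}
Only the summands $P=\IC(B)$ attached to the open stratum $S$ contribute non-torsion sheaves, and they do so through $\cH^0(P)$. By Lemma~\ref{lemma:depth}, $P$ lies in degrees $\geq0$ and $\cH^i_{\partial S}(P)=0$ for $i<2$. So $\cH^0(P)$ is the direct image of $B$ from the complement of a subset of codimension $\geq2$, and is reflexive.
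\end{proof}

\subsection{The Hitchin map}
From now on we are in the Dolbeault case, and $Z$ is stable under the action of $\CC^*$ that scales the Higgs field $\varphi_z$ of the principal bundle. Write $\dim Z=2d+\dim\mathfrak g/\mathfrak z$. The Hitchin map $h$ sends $z$ to the sections $p(\varphi_z)\in H^0(X,\Sym^{\deg p}\Omega^1_X)$, where $p$ runs through homogeneous generators of $\CC[\mathfrak g]^G$.

A stratum of codimension $2c$ imposes only $c$ conditions on the Hitchin base, in the following sense.

\begin{lemma}\label{lemma:hitchin}
Let $A\subset Z$ be a closed union of fibers of $h$, and let $S$ be a stratum. Then
\[
\codim_S(A\cap S)\geq\codim_ZA-c_S.
\]
\end{lemma}

\begin{proof}
Take traces in a faithful representation of $G$, and consider on $H^1(X,\ad_\rho)$ the alternating form
\[
\Omega(a,b)=\int_X\tr(a\wedge b)\wedge\frac{\omega^{n-1}}{(n-1)!}.
\]
It satisfies $\Omega(a,jb)=\langle a,b\rangle_{L^2}$, so it is non-degenerate on every $j$-stable subspace. It thus defines a two-form on $Z$ of constant rank $2d$, whose restriction to $S$ has constant rank $2(d-c_S)$. It has weight one for $\CC^*$.

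\emph{The fibers of $h$ are isotropic.} Choose a smooth curve of genus $\geq2$ mapping to $X$, surjectively on fundamental groups, with class proportional to $\omega^{n-1}$. Restriction maps $Z$ to the stable Higgs bundles on the curve, and $\Omega$ is a multiple of the pull-back of their symplectic form. On a curve the general Hitchin fiber is Lagrangian \cite{Fal} and the Hitchin map is flat \cite{Gin}. By specialization all fibers, and all their subvarieties, are isotropic. Hence the fibers of $h|_S$ have codimension at least $d-c_S$ in $S$, and
\begin{equation}\label{equation:first}
\codim_S(A\cap S)\geq d-c_S-\dim h(A).
\end{equation}

\emph{The image of $h$ has dimension at most $d$.} Let $f,g$ be coordinates of $h$, of weights $k,l$. Their differentials are linear forms on $T$, and pairing them by the inverse of $\Omega|_T$ gives a function $\{f,g\}$ of weight $k+l-1$. A harmonic form $a\in T$ moves the Higgs field by $a^{1,0}$, so
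\[
|df_z(a)|\leq\mathrm{const}\cdot\|\varphi_z\|_\infty^{k-1}\,\|a\|_{L^2},
\]
where norms are taken in the harmonic metric of $z$ and the constant is independent of $z$. Simpson's main estimate bounds the Higgs field of a harmonic bundle by an affine function of the supremum of its eigenvalues \cite[Proposition~2.1]{Moc}. Applied on coordinate discs, it gives $\|\varphi_{tz}\|_\infty=O(t)$ as $t\to+\infty$. Since $\Omega(a,jb)=\langle a,b\rangle_{L^2}$, the inverse of $\Omega|_T$ has norm at most one. Therefore
\[
t^{k+l-1}\{f,g\}(z)=\{f,g\}(tz)=O(t^{k+l-2}).
\]
So $\{f,g\}=0$. The differentials of the coordinates of $h$ then span an isotropic subspace of $T^*$, and $\dim h(Z)\leq d$.

It follows that the non-empty fibers of $h$ have codimension at most $d$ in $Z$. So $\codim_ZA\leq d-\dim h(A)$, and we conclude with \eqref{equation:first}.
\end{proof}

\subsection{Generic vanishing}\label{section:GV}
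The fiber at $y\in X$ of the Dolbeault complex of $V_z$ is the Koszul complex of the commuting endomorphisms $\theta_z(v)$, $v\in T_yX$. It is exact unless $0$ is a joint eigenvalue, that is, unless $(y,z)\in I$. This condition says that $\det\theta_z(v)=0$ for all $v$. So it depends only on $y$ and $h(z)$, and it is the same for the dual of $V_z$.

\begin{proof}[Proof of Theorem~\ref{theorem:B}]
Let $I_z\subset X$ be the fiber of $I$ over $z$, and let $A_i=\{z\mid\dim I_z\geq i\}$. This is a closed union of fibers of $h$, of codimension at least $i-\delta$. The Dolbeault complex of $V_z$ lies in degrees $[0,n]$ and its cohomology sheaves are supported on $I_z$. Hence $\Sigma^i(K)\subset A_i$ for $i\geq0$. Also $\Sigma^{-i}(K)=\Sigma^i(K)$ by hard Lefschetz. For a stratum $S\subset\Sigma^i(K)$, Lemma~\ref{lemma:hitchin} gives
\begin{equation}\label{equation:bound}
c_S\geq i-\delta.
\end{equation}
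With Lemma~\ref{lemma:strata} this is the codimension estimate. If $B_{S,k}\neq0$, we may take $i=|k|+c_S$ in \eqref{equation:bound}, which gives $|k|\leq\delta$.

Suppose that equality holds in \eqref{equation:bound}. Some summand $\IC(B_{S',k})$ has a non-zero fiber on $S$ in degree $i-k\geq i-\delta=c_S$. By Theorem~\ref{theorem:abstract}(1), $S'=S$ and $k=\delta$. The fiber of $\IC(B_{S,\delta})[-\delta]$ at a point of $S$ has dimension at least $\binom{2c_S}{l}$ in degree $i-l$. By semicontinuity the resulting inequality extends to $\overline S$.
\end{proof}

\begin{remark}
The estimate has to depend on the linear representation of $G$. For the adjoint representation and trivial $W$, one has $H^1(X,\ad_\rho)\neq0$ on all of $Z$ as soon as $d>0$, whatever $n$ is. In that case $I=X\times Z$ and $\delta=n$.
\end{remark}

\subsection{Unitary bundles}\label{section:unitary}
Assume that $W$ is unitary. Then $\CC^*$ preserves the Betti numbers and hence, being connected, each stratum. Its fixed locus in $Z$ is $\{\varphi_z=0\}$. Indeed, an automorphism of a bundle that is the identity at the base point has constant characteristic polynomial and is unipotent, so it cannot rescale a non-zero Higgs field. Thus $N$ is smooth, and so are the scheme-theoretic intersections $S\cap N$.

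At $z\in N$, the spaces $T$ and $T_0$ are stable under $\CC^*$. They split into parts of types $(1,0)$ and $(0,1)$, which are exchanged by $j$, and $N$ is tangent to the second part. Consequently
\begin{equation}\label{equation:half}
\codim_N(S\cap N)=c_S
\end{equation}
whenever $S$ meets $N$. We also see that the branch $T=T^{0,1}\oplus jT^{0,1}$ is determined by $T^{0,1}$, so the finite map $N\to R$ is birational onto its image. Taking for $Z$ the normalized components of $R$, we obtain all normalized components of the space of framed stable bundles with vanishing Chern classes, as stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{theorem:C}]
(1) Let $\mu:Z\to Z$ be the action of $2\in\CC^*$. Multiplication by $2^p$ on $\Omega^p_X\otimes\cV$ gives an isomorphism $\psi:K\to\mu^*K$, which commutes with $L$ up to a scalar. By \S~\ref{section:perverse} it respects Deligne's distinguished decomposition. By uniqueness it also respects the decomposition by supports. On $N$ we have
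\[
K|_N=\bigoplus_pR\pi_*(\Omega^p_X\otimes\cV)[n-p],
\]
and $\psi$ acts on the summand $p$ by $2^p$. The projectors on these summands are polynomials in $\psi$, so they commute with those of Theorem~\ref{theorem:abstract}. Thus
\[
R\pi_*\cV[n]\simeq\bigoplus_{S,k}F_{S,k}[-k],
\]
where $F_{S,k}$ is the part $p=0$ of the derived restriction of $\IC(B_{S,k})$ to $N$. It remains to show that $F=F_{S,k}$ is a torsion-free sheaf on $\overline{S\cap N}$.

At $z\in N$, choose the $a_l$ of \eqref{equation:sigma} in $T^{1,0}$, so that $\sigma$ raises $p$ by one. By Theorem~\ref{theorem:abstract}(2), every element of positive degree in the fiber of $\IC(B_{S,k})$ is in the image of $\sigma$. So the fibers of $F$ lie in degrees $\leq0$.

By Theorem~\ref{theorem:abstract}(1), the fibers of $F$ along $S'\cap N$ lie in degrees $\geq-c_{S'}$, strictly if $S'\neq S$. Using \eqref{equation:half}, we apply Lemma~\ref{lemma:depth} on $N$ twice. With $Y=N$ and $s=0$, it shows that $F$ is a sheaf. With $Y=\partial S\cap N$ and $s=1$, it shows that $F$ has no section supported on $\partial S\cap N$. Away from $\partial S$, the sheaf $F$ is a direct summand of $\mathcal Tor_{c_S}^{\cO_Z}(\iota_*B_{S,k},\cO_N)$. This is a vector bundle on $S\cap N$, because that intersection is smooth. So $F$ embeds in the direct image of a vector bundle on $S\cap N$, as required.

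(2) Let $Y$ be a component of $\{z\in N\mid H^i(X,V_z)\neq0\}$. Let $z\in Y$ be general and let $S$ be its stratum. By \eqref{equation:half}, $c_S\leq\codim_NY$. Since $V_z$ is unitary, Hodge symmetry gives a non-zero $\alpha\in H^0(X,\Omega^i_X\otimes V_z^*)$, which is a class in $H^i_{\mathrm{Dol}}(X,V_z^*)$.

By duality, the Dolbeault Betti numbers of $\cV^*$ are constant on the smooth variety $S$, so cohomology commutes with base change there. Hence $\alpha$ extends to a hypercohomology class of the relative Dolbeault complex on $X\times S'$, for an affine neighborhood $S'$ of $z$ in $S$.

Take $y\in X$ general, so that $\alpha(y)\neq0$, and put $A_y=\{z'\mid(y,z')\in I\}$. The restriction of the relative Dolbeault complex to $\{y\}\times S'$ is a complex $\mathcal D$ of vector bundles in non-negative degrees, exact outside $A_y$. Its differential vanishes at $z$, and our class specializes there to $\alpha(y)$. So $\cH^i(\mathcal D)\neq0$. Lemma~\ref{lemma:depth} forces $\codim_S(A_y\cap S)\leq i$. By Lemma~\ref{lemma:hitchin},
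\[
i\geq\kappa-c_S\geq\kappa-\codim_NY.
\]
This is the codimension estimate. The vanishing of $R^i\pi_*\cV$ for $i<\kappa$ follows from Lemma~\ref{lemma:depth} with $s=\kappa$.
\end{proof}

\end{document}
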